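\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\on}{\ \mathrm{on}\ }
\newcommand{\DB}{\underline{\Omega}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Kos}{Kos}

\title{Grothendieck groups, Atiyah classes and rational singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

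\begin{abstract}
Let $R$ be an excellent henselian normal local domain with residue field $\C$, and let $G_0(R)$ be the Grothendieck group of finitely generated $R$-modules. We prove that if $G_0(R)$ has countable rank, then $R$ has rational singularities, provided that $R$ is Cohen--Macaulay or has an isolated singularity. This extends a classical theorem on surfaces to every dimension. As an application, an isolated hypersurface singularity of positive even dimension has a finitely generated Grothendieck group if and only if it is of type ADE.
\end{abstract}

\maketitle

\section{Introduction}
Let $R$ be a complete normal local domain with residue field $\C$. If $\dim R=2$, then by work of Mumford, Storch and Lipman the class group of $R$ is finitely generated exactly when $R$ has a rational singularity, see \cite[\S 17]{Lip}. In higher dimension the class group cannot play this role, since every isolated hypersurface singularity of dimension at least four is factorial. A natural replacement is the Grothendieck group $G_0(R)$, which records cycles of every dimension. This group was studied by Dao, Iyama, Takahashi and Vial \cite{DITV}. They showed that it is finitely generated if $R$ has a noncommutative resolution. They used it to prove rationality for surfaces and for standard graded Cohen--Macaulay rings whose singularities are rational away from the vertex. Their work leaves the following problem open in dimension at least three: \emph{if $R$ is Cohen--Macaulay and $G_0(R)$ is finitely generated, does $R$ have rational singularities?} In this article we show that it does.

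\subsection{Main results}
The rank of an abelian group $G$ is the cardinal $\dim_\Q G\otimes\Q$. Our first theorem makes no assumption on the singular locus. It applies to complete local rings, to analytic local rings, and to henselizations of local rings of complex varieties.

\begin{thm}\label{main_CM}
Let $R$ be an excellent henselian normal local domain whose residue field $K$ is uncountable, algebraically closed and of characteristic zero. Let $\pi:Y\to\Spec R$ be a resolution. Assume that the rank of $G_0(R)$ is less than $|K|$. Then:
\begin{enumerate}
\item For every $i>0$, the support of $R^i\pi_*\cO_Y$ has codimension at least $i+2$.
\item If $R$ is Cohen--Macaulay, then $R$ has rational singularities.
\end{enumerate}
\end{thm}

For isolated singularities, the Cohen--Macaulay property becomes part of the conclusion. We also obtain a vanishing theorem for the Du Bois complexes $\DB^p$.

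\begin{thm}\label{main_isolated}
Let $R$ be an excellent henselian normal local domain with residue field $\C$ and an isolated singularity. If $G_0(R)$ has countable rank, then $R$ has a rational singularity. Moreover, if $\widehat R\cong\widehat\cO_{X,x}$ for a complex variety $X$, then $\mathcal H^q(\DB^p_X)_x=0$ for all $q>p$.
\end{thm}

Together, these results characterize the simple singularities.

\begin{thm}\label{main_ADE}
Let $R=\C[[x_0,\dots,x_n]]/(\phi)$ be an isolated singularity of even dimension $n\geq 2$. The following are equivalent:
\begin{enumerate}
\item $G_0(R)$ has countable rank;
\item $G_0(R)$ is finitely generated;
\item $\phi$ is of type ADE.
\end{enumerate}
\end{thm}

For a Cohen--Macaulay ring, $G_0(R)$ is generated by maximal Cohen--Macaulay modules. So Theorem~\ref{main_CM} has the following consequence.

\begin{cor}
A Cohen--Macaulay complete normal local domain with residue field $\C$ and a non-rational singularity has uncountably many maximal Cohen--Macaulay modules whose classes in $G_0(R)\otimes\Q$ are linearly independent.
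\end{cor}

\begin{rem}
The hypotheses on the ring and on its residue field are both needed. For a normal local surface, $G_0$ is finitely generated if the class group is. The Zariski local ring of $x^2+y^3+z^7=0$ at the origin is factorial and not rational, so one cannot omit the henselian condition. The class group of $\Q[[x,y,z]]/(x^3+y^3+z^3)$ is finitely generated by the Mordell--Weil theorem, so one cannot allow arbitrary residue fields. Theorem~\ref{main_ADE} fails in odd dimension: by Kn\"orrer periodicity, $uv+g(x,y)$ has finitely generated $G_0$ for every reduced plane curve singularity $g$.
\end{rem}

\begin{rem}
For a ring which is neither Cohen--Macaulay nor an isolated singularity, we prove only Theorem~\ref{main_CM}(1). We do not know whether the Grothendieck group of such a ring can have countable rank.
\end{rem}

The proof of Theorem~\ref{main_CM} runs as follows. After completion, many derivations of the field $K$ act on the resolution $Y$, and each of them gives a natural transformation $\mathrm{Id}\to[1]$ of the derived category. Composing $m$ of them and taking the trace, we obtain a homomorphism $K_0(Y)\to H^m(Y,\cO_Y)$. It vanishes on sheaves supported on the exceptional divisor, so it is defined on $G_0(R)$. If $m$ bounds the dimension of the fibres of $\pi$, we realize a nonzero value by a Koszul complex with transcendental coefficients. Hensel's lemma separates the useful part of the support of this complex from the rest. Algebraically independent coefficients then give linearly independent classes.

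\subsection{Related work}
The principle that coherent cohomology forces groups of cycles to be large goes back to Mumford \cite{Mum}. The use of derivations of the ground field for this purpose is due to Bloch \cite{Blo}, and it was developed by Srinivas and by Green and Griffiths \cite{GG}. The graded case in \cite{DITV} is proved by passing to the Chow groups of a projective variety, a reduction that is not available for a general local ring.

The proof of Theorem~\ref{main_isolated} relies on Drinfeld's vanishing theorem for $K_{-1}$ \cite{Dri} and on the description of Bass' $NK$-groups by Corti\~nas, Haesemeyer, Walker and Weibel \cite{CHWW}. The relation between $K$-regularity and higher Du Bois singularities is studied by Shen \cite{Shen}. The last step of our proof applies the method of Bloch and Srinivas \cite{BS} to the motive of the link. A general form of that method for mixed motives is due to Bondarko and Sosnilo \cite{BoS}. Finally, Theorem~\ref{main_ADE} is a $K$-theoretic analogue of the characterization of simple singularities by finite Cohen--Macaulay type \cite{Kno,BGS}.

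\subsection{Organization of the article}
In Section~\ref{section_characters} we define the characters attached to derivations and compute them on two kinds of complexes. In Section~\ref{section_CM} we prove Theorem~\ref{main_CM}. In Section~\ref{section_isolated} we prove Theorem~\ref{main_isolated}, and in Section~\ref{section_ADE} we prove Theorem~\ref{main_ADE}.

\section{Characters attached to derivations}\label{section_characters}
In this section $W$ is a separated noetherian $\Q$-scheme and $m\geq1$. A perfect complex $F$ on $W$ has an Atiyah class $\At(F):F\to F\otimes\Omega^1_{W/\Q}[1]$ and a Chern character
$$\ch_m(F)=\tfrac{1}{m!}\operatorname{tr}(\At(F)^m)\in H^m(W,\Omega^m_{W/\Q}).$$
We use the following standard properties, see \cite[Chapter V]{Ill} and \cite{ALJ}. The class $\ch_m$ is additive on $K_0(W)$. If $F$ is acyclic outside a closed subset $C$, then $\ch_m(F)$ has a canonical lift to $H^m_C(W,\Omega^m_{W/\Q})$, and this lift commutes with pullback. For the structure sheaf of the origin in $\A^m_\Q$, the lift is $\pm\theta\,dz_1\wedge\dots\wedge dz_m$, where $\theta\in H^m_{\{0\}}(\A^m_\Q,\cO)$ is the class of $1/(z_1\cdots z_m)$.

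\begin{defn}
Let $\delta=(\delta_1,\dots,\delta_m)$ be derivations of $\cO_W$. We define
$$\ch_\delta:K_0(W)\to H^m(W,\cO_W)$$
by composing $\ch_m$ with the contraction $da_1\wedge\dots\wedge da_m\mapsto\det(\delta_ja_i)$.
\end{defn}

\begin{lem}\label{lem_divisor}
Let $i:D\to W$ be an effective Cartier divisor whose ideal is preserved by every $\delta_j$. Then $\ch_\delta(i_*G)=0$ for every vector bundle $G$ on $D$.
\end{lem}

\begin{proof}
Put $F=i_*G$. Up to sign, the contraction of $\At(F)$ with $\delta_j$ is the class of the self-extension $F\oplus F$ of $F$ with module structure
$$a\cdot(v,v')=(av,\ av'+\delta_j(a)v).$$
The ideal of $D$ annihilates this module, so the extension comes from $D$. The class $\ch_\delta(F)$ is the trace of a linear combination of products of $m$ such extensions. It therefore lies in the image of the map induced on $H^m$ by
$$i_*\mathcal{E}nd(G)\longrightarrow R\mathcal{H}om_W(F,F)\xrightarrow{\ \operatorname{tr}\ }\cO_W.$$
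This composition is a morphism of sheaves. It is zero, since a local equation of $D$ annihilates the source and is a nonzerodivisor on the target.
\end{proof}

\begin{defn}
Let $U\subset W$ be open and let $w=(w_1,\dots,w_m)$ be regular functions on $U$. A \emph{piece} of $w$ is a subset $C$ which is open and closed in the zero locus $Z(w)\subset U$, and closed in $W$.
\end{defn}

Let $C$ be a piece of $w$ and put $U'=U\setminus(Z(w)\setminus C)$. The Koszul complex of $w$ on $U'$ is acyclic outside $C$, so it extends by zero to a perfect complex $\Kos(w)_C$ on $W$. We regard $w$ as a morphism $U'\to\A^m_\Q$. For $g\in\cO(U)$, we write
$$\langle g/w\rangle_C\in H^m(W,\cO_W)$$
for the image of $g\cdot w^*\theta\in H^m_C(U',\cO)=H^m_C(W,\cO)$. This class commutes with arbitrary pullback. The sequence $w$ need not be regular.

\begin{lem}\label{lem_Koszul}
We have $\ch_\delta(\Kos(w)_C)=\pm\langle\det(\delta_jw_i)/w\rangle_C$.
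\end{lem}

\begin{proof}
The class with supports in $C$ can be computed on $U'$. There the complex is the derived pullback of the structure sheaf of the origin. Hence its Chern character is $\pm w^*\theta\,dw_1\wedge\dots\wedge dw_m$, and it remains to contract with $\delta$.
\end{proof}

\section{Rationality of Cohen--Macaulay singularities}\label{section_CM}
Let $(R,\m,K)$ be an excellent henselian normal local domain, with $K$ uncountable, algebraically closed and of characteristic zero. By Hensel's lemma $R$ contains a coefficient field, which we identify with $K$. The sheaves $R^i\pi_*\cO_Y$ do not depend on the resolution. By Hironaka's theorem we may choose $Y\subset\mathbb P^r_R$ so that $\pi$ is an isomorphism over the regular locus $V$, and $E=Y\setminus V$ is a union of regular divisors $E_j$. A hat denotes base change to $\widehat R$, and a subscript $f$ denotes localization at $f\in R$.

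\begin{thm}\label{thm_large}
Let $m\geq1$ and let $\p$ be a prime of height at most $m+1$. If $H^m(Y,\cO_Y)_\p\neq0$, then $G_0(R)$ has rank at least $|K|$.
\end{thm}

Fix such $m$ and $\p$, and put $H=H^m(Y,\cO_Y)$.

\subsection{A representative of a cohomology class}
The fibre of $\pi$ over $\p$ has dimension at most $m$. Hence there are linear forms $u_0,\dots,u_m$ with rational coefficients and no common zero on this fibre. By properness, they have no common zero on $Y_f$ for some $f\notin\p$. If $\p=\m$ we take $f=1$. Otherwise we may and do take $f\in\m$.

Let $U=\Spec B$ be the open subset $u_0\neq0$ of $Y_f$, and put $y_i=u_i/u_0$ for $1\leq i\leq m$. The set $C_0=Z(y)$ is closed in $Y_f$. Thus $\Spec B/(y)$ is proper and affine, and hence finite, over $R_f$. The complement $Y_f\setminus C_0$ is a union of $m$ affine open subsets, so its $m$-th cohomology vanishes. It follows that
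$$H^m_{(y)}(B)=H^m_{C_0}(Y_f,\cO)\longrightarrow H^m(Y_f,\cO)=H_f$$
is surjective. Since $H_f\neq0$, after replacing the $y_i$ by powers we find $g\in B$ with
$$\alpha:=\langle g/y\rangle_{C_0}\neq0.$$
For a tuple of parameters $s=(s_1,\dots,s_m)$, put
$$w_s=(y_1-s_1g,\ y_2-s_2,\ \dots,\ y_m-s_m).$$

\begin{prop}\label{prop_move}
After multiplying $y$ and $g$ by powers of $f$, there are an integer $N\geq0$ and a nonzero polynomial $Q\in K[t_1,\dots,t_m]$ with the following property. For every $c\in K^m$ with $Q(c)\neq0$, the sequence $w=w_{f^Nc}$ has a piece $C$ in $Y_f$ with $\langle g/w\rangle_C\neq0$.
\end{prop}

\begin{proof}
We use the following form of Zariski's main theorem \cite[18.5.11]{EGA}. Let $Z$ be an affine scheme of finite type over a henselian local ring. Then every finite set of isolated points of its closed fibre is the closed fibre of a unique open and closed subscheme of $Z$ which is finite over the base.

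\emph{Case 1: $\p=\m$.} Here $f=1$. The zero locus of $w_t$ in $\Spec(B/\m B)\times\A^m_K$ has finite fibre over $t=0$. We apply the statement above over the henselization of $\A^m_K$ at $0$ and spread out. This gives a connected affine \'etale neighbourhood $(T,o)$ of $0$ and an open and closed subscheme $\mathcal C$ of the zero locus over $T$, which is finite over $T$ and contains the whole fibre over $o$.

Let $\tau\in T(K)$ have image $c\in K^m$. The points of $\mathcal C_\tau$ are isolated in the closed fibre of $\Spec B/(w_c)$. They determine an open and closed subscheme $C_\tau$, finite over $R$, which is therefore a piece of $w_c$. Put $\alpha_\tau=\langle g/w_c\rangle_{C_\tau}$. Then $\alpha_o=\alpha$.

By the theorem on formal functions, $\alpha$ has nonzero restriction to $Y_a=Y\otimes R/\m^a$ for some $a$. The set $\mathcal C$ is a piece of $w_t$ in $Y_a\times_KT$, and so it defines a class in
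$$H^m(Y_a\times_KT,\cO)=H^m(Y_a,\cO)\otimes_K\cO(T).$$
The value of this class at $\tau$ is $\alpha_\tau|_{Y_a}$. Hence $\alpha_\tau\neq0$ for all $\tau$ in an open neighbourhood of $o$. The image of this neighbourhood in $\A^m_K$ contains a nonempty set of the form $\{Q\neq0\}$.

\emph{Case 2: $\p\neq\m$.} We first construct a model over $R$. Let $b_1,\dots,b_l$ generate the $R_f$-algebra $B$. Since $B/(y)$ is finite over $R_f$, after multiplying the $b_j$ by a power of $f$ we have relations
$$P_j(b_j)=\sum_i a_{ji}y_i,$$
with $P_j$ monic over $R$ and $a_{ji}\in B$. Choose $M$ such that $f^Mg$ and all $f^Ma_{ji}$ lie in $R[b]$. Replace $g$ by $f^Mg$ and $y$ by $f^{-M}y$. This multiplies $\alpha$ by a unit of $R_f$. The subring $B_0=R[b,y]$ of $B$ now contains $g$ and satisfies $B_0[1/f]=B$, and $B_0/(y)$ is finite over $R$.

Let $R\to R'$ be a local homomorphism of noetherian henselian local rings, and let the $s_i$ lie in the maximal ideal of $R'$. The closed fibre of $\Spec(B_0\otimes_RR')/(w_s)$ is independent of $s$, so it is finite. Take the open and closed subscheme, finite over $R'$, which contains the whole closed fibre. Inverting $f$, we obtain a piece $C_s$ of $w_s$ in $Y_f\otimes_RR'$. Put $\alpha_s=\langle g/w_s\rangle_{C_s}$. This construction commutes with local homomorphisms in $R'$, and for $s=0$ it gives the image of $\alpha$.

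For $R'=\widehat R[[t_1,\dots,t_m]]$ and $s=t$, flat base change gives $\alpha_t\in\widehat H[[t]][1/f]$. Choose $e$ such that $f^e\alpha_t$ comes from $\widehat H[[t]]$. Let $\overline H$ be the image of $\widehat H$ in $\widehat H_f$. For $N\geq1$ and $c\in K^m$, we evaluate at $t=f^Nc$ and at $t=0$ and obtain
$$f^e\alpha_{f^Nc}-f^e\alpha\in f^N\overline H.$$
The element $f^e\alpha$ of $\overline H$ is nonzero by faithful flatness. Since $\overline H$ is finitely generated and $f\in\m$, Krull's intersection theorem gives $N\geq1$ with $f^e\alpha\notin f^N\overline H$. For this $N$ we have $\alpha_{f^Nc}\neq0$ for all $c$. The pieces $C_{f^Nc}$ are defined over $R$, so we can take $Q=1$.
\end{proof}

\subsection{Independent classes}
\begin{proof}[Proof of Theorem~\ref{thm_large}]
Write $\widehat R=K[[x_1,\dots,x_d]]/J$. The element $f$, the equations of $Y$ and of the $E_j$ in $\mathbb P^r_R$, and expressions for $y_i$ and $g$ as quotients of forms involve finitely many elements of $R$. Lift these elements to power series. Let $k\subset K$ be a countable subfield containing the coefficients of these power series, of a finite set of generators of $J$, and of $Q$.

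A $k$-derivation of $K$ acts on power series coefficientwise, and it preserves $J$. We let it act trivially on the homogeneous coordinates of $\mathbb P^r$. It then induces a derivation of $\cO_{\widehat Y}$ which preserves the ideal of each $\widehat E_j$ and kills $f$, $g$ and the $y_i$. Thus an $m$-tuple $\delta$ of such derivations gives a homomorphism
$$\chi_\delta:K_0(Y_f)\longrightarrow K_0(\widehat Y_f)\xrightarrow{\ \ch_\delta\ }\widehat H_f.$$
Consider the localization sequence
$$G_0(E_f)\longrightarrow K_0(Y_f)\longrightarrow G_0(V_f)\longrightarrow0.$$
The first group is generated by vector bundles on the regular schemes $(E_j)_f$. By Lemma~\ref{lem_divisor}, the homomorphism $\chi_\delta$ factors through $G_0(V_f)$.

A transcendence basis of $K$ over $k$ has cardinality $|K|$. Partition it into $m$-tuples $c^\lambda=(c^\lambda_1,\dots,c^\lambda_m)$, and let $\delta^\lambda_j=\partial/\partial c^\lambda_j$. We have $Q(c^\mu)\neq0$ for every $\mu$. Let $C^\mu$ be the piece of $w^\mu=w_{f^Nc^\mu}$ given by Proposition~\ref{prop_move}, and put $F_\mu=\Kos(w^\mu)_{C^\mu}$. The determinant $\det(\delta^\lambda_jw^\mu_i)$ is $\pm f^{Nm}g$ if $\lambda=\mu$, and zero otherwise. By Lemma~\ref{lem_Koszul},
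$$\chi_{\delta^\lambda}(F_\mu)=\begin{cases}\pm f^{Nm}\langle g/w^\mu\rangle_{C^\mu},&\lambda=\mu,\\0,&\lambda\neq\mu.\end{cases}$$
The first value is nonzero, because $H_f\to\widehat H_f$ is injective and $f$ is invertible. Since $\widehat H_f$ is a $\Q$-vector space, the classes $[F_\mu]$ are linearly independent in $G_0(V_f)\otimes\Q$. Finally, $G_0(V_f)$ is a quotient of $G_0(R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_CM}]
Part (1) follows from Theorem~\ref{thm_large}. For part (2), suppose that $\p$ is a minimal prime of the support of $\bigoplus_{i>0}H^i(Y,\cO_Y)$, and let $h$ be its height. Let $Y'=Y\otimes R_\p$, with closed fibre $Z$. By minimality and normality, $R\pi_*\cO_{Y'}=\cO$ on the punctured spectrum of $R_\p$. Since $R_\p$ is Cohen--Macaulay,
$$H^i(Y'\setminus Z,\cO)=H^{i+1}_\p(R_\p)=0\qquad\text{for }0<i<h-1.$$
The dual form of Grauert--Riemenschneider vanishing says that $H^i_Z(Y',\cO)=0$ for $i<h$. It holds for excellent $\Q$-schemes by \cite{Mur}. Therefore $H^i(Y',\cO)=0$ for $0<i<h-1$. For positive $i\geq h-1$, the same group vanishes by part (1). This contradicts the choice of $\p$.
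\end{proof}

\section{Rationality of isolated singularities}\label{section_isolated}
Let $R$ be as in Theorem~\ref{main_isolated}, with $G_0(R)$ of countable rank. We may assume $n=\dim R\geq2$. By \cite[Theorem 3.8]{Art}, we have $\widehat R\cong\widehat\cO_{X,x}$ for a complex variety $X$. Fix any such $X$, and shrink it so that it is affine and normal and $V=X\setminus\{x\}$ is smooth. In this section $Y\to X$ is a projective resolution which is an isomorphism over $V$, and whose reduced fibre $E$ over $x$ is a simple normal crossing divisor. By flat base change, $R$ is rational if and only if $H^i(Y,\cO_Y)=0$ for all $i>0$.

We fix models of these varieties over a countable subfield $k_0\subset\C$, and write $X_A$ for the base change to a $k_0$-algebra $A$. We use nonconnective $K$-theory with supports \cite{TT} and homotopy $K$-theory $KH$.

\begin{lem}\label{lem_constant}
Let $\mathcal G$ be a functor from commutative $k_0$-algebras to $\Q$-vector spaces. Assume that it commutes with filtered colimits and takes finite field extensions to injections. If $\mathcal G(\C)$ is countable, then there is a countable algebraically closed field $k_0\subset k\subset\C$ such that $\mathcal G(k)\to\mathcal G(F)$ is bijective for every field extension $F/k$.
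\end{lem}

\begin{proof}
A field extension of $F$ is a union of finitely generated $F$-algebras, and each of these maps to a finite extension of $F$. Hence $\mathcal G$ takes every field extension to an injection. Choose $k$ such that $\mathcal G(k)\to\mathcal G(\C)$ is surjective. A finitely generated extension $F/k$ embeds in $\C$ over $k$, which proves the claim for such $F$. The general case follows by passing to the colimit.
\end{proof}

By the existence of transfers, the first two hypotheses hold for the functors $A\mapsto K_{-1}(X_A\on x_A)_\Q$ and $A\mapsto KH_{-1}(X_A\on x_A)_\Q$.

\subsection{Vanishing for the Du Bois complexes}
We recall the following result.

\begin{thm}[\cite{CHWW}]\label{thm_CHWW}
Let $X$ be an affine scheme of finite type over $\C$. For $j>0$,
$$NK_{-j}(X)\cong t\Q[t]\otimes_\Q\bigoplus_{p\geq0}H^{p+j}_{\mathrm{cdh}}(X,\Omega^p_{/\Q}).$$
If $NK_{-j}(X)=0$, then $X$ is $K_{-j}$-regular.
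\end{thm}

\begin{prop}\label{prop_DB}
The group $KH_{-1}(X\on x)_\Q$ is countable, and $\mathcal H^q(\DB^p_X)=0$ for $q>p$.
\end{prop}

\begin{proof}
Drinfeld \cite[Theorem 3.7]{Dri} proved that $K_{-1}$ of a henselian local ring is zero. Hence $K_{-1}(R\on\m)$ is a quotient of $K_0$ of the punctured spectrum. The punctured spectrum is regular, so this group is in turn a quotient of $G_0(R)$. Moreover, $K$-theory with supports at a point depends only on the completed local ring \cite[Theorem 7.1]{TT}. Thus Lemma~\ref{lem_constant} applies to $\mathcal G(A)=K_{-1}(X_A\on x_A)_\Q$, and it gives $\mathcal G(\C)=\mathcal G(\C(t))$.

We claim that $\mathcal G(\C[t])\to\mathcal G(\C(t))$ is injective. A class in the kernel vanishes over a nonempty open subset $T\subset\A^1$. By the Mayer--Vietoris sequence it glues with the zero class over $T\cup\{\infty\}$, so it extends over $\mathbb P^1$. By the projective bundle formula, its restriction over $\A^1$ is constant. It vanishes over the points of $T$, so it is zero.

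It follows that $\mathcal G(\C[t])=\mathcal G(\C)$. Since $V$ is smooth and $NK_{-1}(X)$ is a $\Q$-vector space, this says that $NK_{-1}(X)=0$. By Theorem~\ref{thm_CHWW}, $X$ is $K_{-1}$-regular. Therefore it is $K_{-j}$-regular for all $j\geq1$, and $K_{-1}(X)=KH_{-1}(X)$, see \cite[Chapters IV.12 and V.8]{Wei}. Comparing the localization sequences for $V\subset X$, we find that $K_{-1}(X\on x)\to KH_{-1}(X\on x)$ is surjective. This proves the first assertion.

Theorem~\ref{thm_CHWW} also gives $H^q_{\mathrm{cdh}}(X,\Omega^p_{/\Q})=0$ for all $q>p$. The kernel of the surjection $\Omega^p_{/\Q}\to\Omega^p_{/\C}$ of cdh sheaves has a filtration with quotients $\Omega^a_{\C/\Q}\otimes_\C\Omega^{p-a}_{/\C}$, where $1\leq a\leq p$. By induction on $p$, we obtain $H^q_{\mathrm{cdh}}(X,\Omega^p_{/\C})=0$ for $q>p$. This group is the module of sections of $\mathcal H^q(\DB^p_X)$, see \cite{HJ}.
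\end{proof}

For $i>0$, the module of sections of $\mathcal H^i(\DB^0_X)$ is $H^i(Y,\cO_Y(-E))$. So Proposition~\ref{prop_DB} gives $H^i(Y,\cO_Y)\cong H^i(E,\cO_E)$ for $i>0$. Theorem~\ref{main_isolated} is therefore a consequence of the next proposition.

\subsection{The motive of the link}
\begin{prop}\label{prop_link}
We have $H^i(E,\cO_E)=0$ for all $i>0$.
\end{prop}

\begin{proof}
Let $k$ be the field given by Lemma~\ref{lem_constant} for the functor $A\mapsto KH_{-1}(X_A\on x_A)_\Q$. We work with the models over $k$, in the triangulated category of motives with rational coefficients. Recall that $\bigoplus_p\Q(p)[2p]$ represents rational homotopy $K$-theory \cite{CD}. Define a motive $L$ by the triangle
\begin{equation}\label{eq_link}
L\longrightarrow M(E)\longrightarrow M(Y/V)\longrightarrow L[1].
\end{equation}
For a smooth $k$-variety $T$, put
$$A^j(T)=\bigoplus_p\Hom(L\otimes M(T),\Q(p)[2p+j]).$$
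For a finitely generated field $F/k$, define $A^j(F)$ by passing to the colimit.

\emph{Step 1: fields.} Negative $G$-groups vanish, so \eqref{eq_link} identifies $A^0(F)$ with the cokernel of $G_0(E_F)_\Q\to KH_0(E_F)_\Q$. Descent for abstract blow-ups \cite{Hae} gives an exact sequence
$$G_0(E_F)\oplus K_0(F)\longrightarrow KH_0(E_F)\longrightarrow KH_{-1}(X_F\on x_F)\longrightarrow0.$$
By the choice of $k$, the map $A^0(k)\to A^0(F)$ is surjective for every $F$.

The residue map $A^j(F(t))\to A^{j+1}(F)$ at $t=0$ is surjective, since multiplication by the symbol $\{t\}$ is a section up to sign. It vanishes on classes coming from $k$. Hence $A^1(F)=0$ for every $F$, and by induction $A^j(F)=0$ for all $j>0$.

\emph{Step 2: smooth varieties.} The graded pieces of the coniveau filtration on $A^j(T)$ are subquotients of $\bigoplus_{z\in T}A^j(k(z))$. Thus $A^j(T)=0$ for $j>0$.

Now take a class in $A^0(T)$ which is supported in codimension $d$. Its components at the generic points $z$ of the support come from elements $a_z\in A^0(k)$. After subtracting $\sum_z a_z\times[\overline z]$, we obtain a class supported in codimension $d+1$. Repeating this, we see that
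$$A^0(k)\otimes\mathrm{CH}^*(T)\longrightarrow A^0(T)$$
is surjective. For $T$ smooth and projective, Poincar\'e duality turns these facts into the following statements.
\begin{enumerate}
\item[(a)] $\Hom(L,M(T)[j])=0$ for $j>0$.
\item[(b)] Every morphism $L\to M(T)$ factors through a finite sum of motives $\Q(p)[2p]$.
\end{enumerate}
For $j>0$, the group $\Hom(M(Y/V),M(T)[j])$ is a summand of $G_{-j}(E\times T)_\Q=0$. Hence (a) and \eqref{eq_link} give
\begin{equation}\label{eq_pure}
\Hom(M(E),M(T)[j])=0\qquad\text{for }j>0.
\end{equation}

\emph{Step 3: the exceptional divisor.} Let $E^{(j)}$ be the disjoint union of the $j$-fold intersections of components of $E$. These varieties are smooth and projective. By the Mayer--Vietoris property for closed covers, the cone of $M(E^{(1)})\to M(E)$ is an iterated extension of the motives $M(E^{(j+1)})[j]$ with $j\geq1$. By \eqref{eq_pure}, the map from $M(E)$ to this cone is zero. Thus $M(E)$ is a direct summand of $M(E^{(1)})$. By (b), the morphism $L\to M(E)$ factors through a sum of motives $\Q(p)[2p]$.

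Apply the Hodge realization \cite{Hub} to \eqref{eq_link}. We obtain an exact sequence of mixed Hodge structures
$$H^i_E(Y)\longrightarrow H^i(E)\longrightarrow H^i(L).$$
The image of the second map is zero for odd $i$, and of type $(i/2,i/2)$ for even $i$. Moreover $H^i_E(Y)\cong H_{2n-i}(E)(-n)$ and $\dim E=n-1$, so $\operatorname{gr}^0_FH^i_E(Y)=0$. It follows that
$$H^i(E,\cO_E)=\operatorname{gr}^0_FH^i(E,\C)=0\qquad\text{for }i>0.\qedhere$$
\end{proof}

\section{Hypersurfaces of even dimension}\label{section_ADE}
Let $(X,x)$ be an isolated hypersurface singularity of dimension $n\geq2$ with equation $\phi$, and let $\widetilde\alpha(\phi)$ be its minimal exponent. We use the following known facts.
\begin{enumerate}
\item[(i)] If $q>0$ and $p+q<n-1$, then $\mathcal H^q(\DB^p_X)=0$ \cite{Ste}.
\item[(ii)] For $p\leq n-2$ the sheaf $\Omega^p_X$ is reflexive. Since $\mathcal H^0(\DB^p_X)$ is torsion-free \cite{HJ}, the natural map $\Omega^p_X\to\mathcal H^0(\DB^p_X)$ is then an isomorphism.
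\item[(iii)] If $\Omega^p_X\to\DB^p_X$ is an isomorphism for all $p\leq l$, then $\widetilde\alpha(\phi)\geq l+1$ \cite{JKSY}.
\item[(iv)] The minimal exponent is additive for sums of functions in disjoint sets of variables. It is at most $r/d$ for a function of multiplicity $d\geq2$ in $r$ variables \cite{MP}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{main_ADE}]
A singularity of type ADE has finitely many indecomposable maximal Cohen--Macaulay modules \cite{Kno}. Thus (3) implies (2), and clearly (2) implies (1).

Assume (1). By finite determinacy we may take $\phi$ to be a polynomial. Let $X$ be a small affine neighbourhood of the origin in its zero locus, and let $p\leq n/2-1$. If $q>p$, then $\mathcal H^q(\DB^p_X)=0$ by Theorem~\ref{main_isolated}. If $0<q\leq p$, then $p+q\leq n-2$, and the same sheaf vanishes by (i). By (ii) and (iii), we conclude that $\widetilde\alpha(\phi)\geq n/2$.

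Let $r$ be the corank of the Hessian of $\phi$. By the splitting lemma, $\phi$ is the sum of $n+1-r$ squares and a function of multiplicity at least three in the other $r$ variables. By (iv),
$$\frac n2\leq\widetilde\alpha(\phi)\leq\frac{n+1-r}{2}+\frac r3,$$
so $r\leq3$. We can therefore write $\phi=\psi(x_0,x_1,x_2)+x_3^2+\dots+x_n^2$.

Put $S=\C[[x_0,x_1,x_2]]/(\psi)$. Since $n-2$ is even, Kn\"orrer periodicity \cite{Kno} identifies the stable categories of maximal Cohen--Macaulay modules over $R$ and over $S$. Their Grothendieck groups are $G_0(R)/\mathbb Z[R]$ and $G_0(S)/\mathbb Z[S]$, so $G_0(S)$ has countable rank. By Theorem~\ref{main_CM}, the Gorenstein surface singularity $S$ is rational. It is therefore a rational double point, and so $\psi$ and $\phi$ are of type ADE.
\end{proof}

\end{document}
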